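\documentclass{article}
\usepackage{amssymb,amsmath}
\usepackage{theorem}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\SN}{\operatorname{SN}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Typical support, catalysis and the strong converse for the entanglement cost}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Many copies of a bipartite quantum state can be decoupled from everything they are correlated with, and left in the same state, using shared randomness and a sublinear amount of communication. Hence the catalytic, the marginal and the ordinary asymptotic LOCC conversion rates coincide for every distillable source and every target. By an argument of Sanov type we deduce the exponential strong converse for the entanglement cost of an arbitrary finite-dimensional mixed state.
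\end{abstract}

\section{Introduction}

The \emph{entanglement cost} $E_C(\sigma)$ is the amount of pure entanglement per copy needed to prepare many copies of a bipartite state $\sigma$ by local operations and classical communication (LOCC). Hayden, Horodecki and Terhal \cite{hht} identified it as the regularization of the entanglement of formation $E_F$ of \cite{bdsw}. Their theorem is about protocols whose entire output is close to $\sigma^{\otimes n}$, with an error tending to zero. There are two natural ways to relax this requirement.

The first is to tolerate a large error. The \emph{strong converse} asserts that this gains nothing: at any rate below $E_C(\sigma)$ the fidelity tends to zero. For pure states it follows from the asymptotic equipartition property (AEP) of the Schmidt coefficients \cite{bbps}. For mixed states, Bowen and Datta \cite{bowendatta} and Buscemi and Datta \cite{buscemidatta} express the cost as an optimization over decompositions of $\sigma^{\otimes n}$, but their formulas do not show that the rate is independent of the error. The usual reduction to a single copy is blocked by the non-additivity of $E_F$ \cite{shor,hastings}.

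The second is to tolerate correlations. One may ask only that each output copy be correct on its own, which gives the \emph{marginal} rate of \cite{fltp}. One may also allow a \emph{catalyst}, an auxiliary entangled system which is returned in its original state but may end up correlated with the output; see the survey \cite{dkms}. Kondra, Datta and Streltsov \cite{kds} showed that asymptotic conversion at unit rate implies catalytic conversion of one copy, and that the two are equivalent for pure states. Ganardi, Kondra and Streltsov \cite{gks} proved that catalytic and marginal conversion are equivalent for distillable states, and that catalysts do not increase the distillation rate of such states. Lami, Regula and Streltsov \cite{lrs} showed that catalysts cannot distil states with positive partial transpose.

To our knowledge it has remained open whether catalytic or marginal rates can exceed the ordinary rate when the target is mixed. This includes the question whether catalysts can lower the entanglement cost. The closest recent results we know, \cite{msr} and \cite{glhl}, show that the generalized Stein's lemma is robust against departures from independence. They concern the relative entropy of entanglement, which in general differs from the cost.

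The present paper answers both questions. For \emph{every distillable source and every target}, catalysts and correlated outputs do not improve the asymptotic rate (Theorem \ref{equiv}). For \emph{every} finite-dimensional state, the strong converse for the entanglement cost holds with an exponentially small fidelity (Corollary \ref{strong}).

Our route to the converse has parallels in the work of Bjelakovi\'{c}, Deuschel, Kr\"{u}ger, Seiler, Siegmund-Schultze and Szko\l a \cite{source} on Sanov's theorem for correlated states. They derive the converse half of a coding theorem from its achievability half. They obtain one typical support for a whole family of states by cutting the family into slices. And they observe that a one-sided bound on a spectrum, which agrees with the mean of that spectrum, forces an AEP. We use such slices in Theorem \ref{sanov}, and in section \ref{seccorr} we carry the last observation over from hypothesis testing to entanglement dilution, with the Schmidt spectrum in place of the spectrum of the reference state. The achievability statement that drives our converse is new: a \emph{refreshing theorem}, which removes the correlations between output copies at zero rate.

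\bigskip

The argument proceeds as follows.

In section \ref{secequiv} we prove the refreshing theorem. A random permutation of $m$ copies spreads them over their typical support and erases almost all of their correlations with the outside. Only a few collective fluctuations, of size $\sqrt m$, retain a memory. We measure these weakly and cancel them by feedback. Done coherently, such a measurement needs only $o(m)$ qubits of communication.

Several ideas in this step come from elsewhere. The small size of the permutation invariant algebra underlies Hayashi's universal tests \cite{hayashi}. The Gaussian description of collective fluctuations is that of quantum local asymptotic normality \cite{kg}, although we need only an elementary form, which we prove. Damping by measurement and feedback goes back to Wiseman and Milburn \cite{wm}. The conversion of quantum query algorithms into communication protocols is due to Buhrman, Cleve and Wigderson \cite{bcw}.

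In section \ref{secsanov} we deduce a theorem of Sanov type. One sequence of tests is typical for all iid states of cost above a given level, and exponentially atypical for all states, however correlated, which can be prepared at a lower rate. This contains the strong converse.

In section \ref{seccorr} we extend the lower bound to ergodic sources and derive the AEP for the Schmidt spectrum. Section \ref{seccor} collects further consequences.

\section{Basic settings and notations}

A bipartite system is a finite-dimensional Hilbert space $X=A\otimes B$, with $A$ held by Alice and $B$ by Bob. The factors of $X^{\otimes n}$ are called sites. For a state $\omega$ on $X^{\otimes n}$ we write $\omega_i$ for the marginal on site $i$, and $\overline\omega=\frac1n\sum_i\omega_i$. Logarithms are natural unless a base is shown. An ebit is a maximally entangled pair of qubits. A test is an operator $0\le T\le\one$.

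The \emph{Schmidt number} $\SN(\omega)$ is the least $r$ such that $\omega$ is a mixture of pure states of Schmidt rank at most $r$ between Alice and Bob. It does not increase under LOCC, even with postselection. The states which LOCC can prepare from a maximally entangled state of rank $r$ are exactly those with $\SN(\omega)\le r$ \cite{th}.

The entanglement of formation $E_F(\omega)$ is the least average entanglement entropy of a decomposition of $\omega$ into pure states, so $E_F\le\log\SN$. The cost $E_C(\sigma)$ is the infimum of the rates $R$ for which there are states $\omega^n$ with $\SN(\omega^n)\le e^{nR}$ and $\|\omega^n-\sigma^{\otimes n}\|_1\to0$. By \cite{hht},
\begin{equation}\label{hht}
E_C(\sigma)=\lim_{n\to\infty}\frac1nE_F(\sigma^{\otimes n})\le E_F(\sigma).
\end{equation}
The function $E_C$ is LOCC monotone, convex \cite{dhr} and continuous \cite{winter}. If two sequences of states on $X^{\otimes n}$ have trace distance tending to zero, their values of $E_F$ differ by $o(n)$ \cite{nielsen}.

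\begin{definition}
Let $\rho,\sigma$ be bipartite states.
\begin{itemize}
\item The \emph{ordinary rate} $R(\rho\to\sigma)$ is the supremum of those $r$ such that, for each $\eta>0$ and all large $n$, some LOCC channel maps $\rho^{\otimes n}$ to within $\eta$ of $\sigma^{\otimes\lfloor rn\rfloor}$ in trace norm.
\item The rate $R_+(\rho\to\sigma)$ is defined in the same way, with $\lfloor\eta n\rfloor$ ebits added to the input.
\item The \emph{correlated rate} $R_c(\rho\to\sigma)$ is the supremum of those $r$ with the following property. For each $\varepsilon>0$ there are integers $l,k\ge1$ with $k\ge rl$, a finite-dimensional bipartite state $\kappa$, and an LOCC channel acting on $\rho^{\otimes l}\otimes\kappa$, whose output consists of $k$ sites and the catalyst system. The marginal of the catalyst is exactly $\kappa$, and the marginal $\mu$ of the $k$ sites satisfies $\|\overline\mu-\sigma\|_1\le\varepsilon$.
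\end{itemize}
An empty supremum is $0$. We call $\rho$ \emph{distillable} if its ordinary rate into ebits is positive.
\end{definition}

The definition of $R_c$ grants both relaxations at once. So the marginal rate, and the asymptotic rate with a correlated catalyst, both lie between $R$ and $R_c$.

A \emph{$q$-qubit protocol} consists of local operations, shared randomness and the exchange of at most $q$ qubits, in finitely many rounds. Classical bits are counted as qubits. By teleportation it can be carried out by LOCC with $q$ ebits. We allow infinite-dimensional local ancillas; after purification only a finite-dimensional subspace of them is ever occupied. We use three facts about such protocols, with constants depending on $\dim X$.

\begin{itemize}
\item[(Q1)] Let $i$ range over $b\ge2$ sites, and let $U_i$ be a unitary on site $i$ and on registers held by Alice. Then $\sum_i|i\rangle\langle i|\otimes U_i$, with the index held by Alice, costs $O(\log b)$ qubits (cf.\ \cite{bcw}). Indeed, Alice sends the index. Controlled on it, Bob swaps his part of site $i$ into a message, and returns both. Alice applies the operation, and the exchange is reversed.

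\item[(Q2)] (Hamiltonian simulation \cite{lc,gslw}.) Let $U$ be a unitary whose compression to a fixed ancilla vector is a self-adjoint operator $H$. For $s\in\mathbb R$ and $0<\varepsilon<1/2$, the unitary $e^{isH}$ is implemented up to an error $\varepsilon$ in diamond norm by a circuit with $O(|s|+\log(1/\varepsilon))$ calls to controlled $U$ and $U^*$. Its other gates act on ancillas only and do not depend on $H$.

\item[(Q3)] (Quantum search \cite{bbht}.) With $O(\sqrt b)$ quantum queries to a string in $\{0,1\}^b$ one finds the position of a $1$ with probability at least $3/4$, if there is one. A wrong position is never reported.
\end{itemize}

\section{Equivalence of correlated and ordinary conversion\label{secequiv}}

\begin{theorem}\label{equiv}
For all bipartite states $\rho,\sigma$ we have
\[
R(\rho\to\sigma)\le R_c(\rho\to\sigma)\le R_+(\rho\to\sigma).
\]
If $\rho$ is distillable, the three rates are equal.
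\end{theorem}

The proof is given in subsection \ref{prfequiv}. It rests on the following statement.

\begin{theorem}[Refreshing]\label{refresh}
For every state $\tau$ on $X$ there are $o(m)$-qubit protocols $\Lambda_m$ on $X^{\otimes m}$ and numbers $\varepsilon_m\to0$ such that
\[
\|(\Lambda_m\otimes\id_Y)(\omega)-\tau^{\otimes m}\otimes\omega_Y\|_1\le\varepsilon_m
\]
for every system $Y$ and every state $\omega$ on $X^{\otimes m}\otimes Y$ whose marginal on $X^{\otimes m}$ is $\tau^{\otimes m}$.
\end{theorem}

\begin{remark}
Discarding the input and preparing $\tau^{\otimes m}$ anew would consume entanglement at the rate $E_C(\tau)$. The protocol keeps the entanglement of the input and removes only its correlations with $Y$.
\end{remark}

\subsection{Damping the collective fluctuations}

Let $K\subseteq X$ be the support of $\tau$ and $d=\dim K$. For $d=1$ the identity channel proves Theorem \ref{refresh}, so assume $d\ge2$. In this subsection and the next, operators on a site act on $K$ and are extended by zero. Put
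\[
\langle x,y\rangle=\Tr(x^*\tau^{-1/2}y\tau^{-1/2}),\qquad |x|=\langle x,x\rangle^{1/2}.
\]
We use the same symbols for the tensor product structure on several sites. H\"older's inequality gives $\|x\|_1\le|x|$, and on one site $\langle\tau,x\rangle=\Tr x$.

Let $V$ be the complex space of traceless operators on $K$, of dimension $D=d^2-1$. For $u\in V$ define
\[
e_m(u)=\Big(\tau+\frac u{\sqrt m}\Big)^{\otimes m}.
\]
Then $\langle e_m(u),e_m(v)\rangle=(1+\langle u,v\rangle/m)^m$. In particular
\begin{equation}\label{enorm}
|e_m(u)|^2\le e^{|u|^2},\qquad|e_m(u)-\tau^{\otimes m}|^2\le e^{|u|^2}-1 .
\end{equation}

\begin{lemma}\label{damp}
There are $g\in(0,1)$ and channels $G_m$ on $K^{\otimes m}$ such that
\[
\lim_{m\to\infty}\big|G_m(e_m(u))-e_m((1-g)u)\big|=0\qquad\text{for all }u\in V.
\]
Up to an error in diamond norm tending to zero, $G_m$ is implemented by a protocol with $O(m^{3/4}\log m)$ qubits.
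\end{lemma}

\begin{proof}
Constants $C$ and $O(\cdot)$ depend only on $\tau$, unless stated otherwise.

1. \emph{Coordinates.} Let $\mathcal H$ be the real space of self-adjoint $h$ on $K$ with $\Tr\tau h=0$. Define an inner product and an antisymmetric map $\Gamma$ on $\mathcal H$ by
\[
\Tr(\tau hf)=(h,f)+i(\Gamma h,f),
\]
and write $\|h\|_\tau=(h,h)^{1/2}$. Since $\tau$ is faithful on $K$, unit vectors $h,f$ satisfy
\[
0<\Tr\tau(h+if)^*(h+if)=2-2(\Gamma h,f).
\]
Hence $\|\Gamma\|<1$.

Extend $(\cdot,\cdot)$ bilinearly to the complexification $\mathcal H_{\mathbb C}$. The map $\Theta a=(\tau a+a\tau)/2$ is a linear bijection from $\mathcal H_{\mathbb C}$ onto $V$, and $\Tr(f\,\Theta a)=(f,a)$. Testing against $f\in\mathcal H$ gives
\begin{equation}\label{leftright}
h\tau=\Theta(h-i\Gamma h),\qquad\tau h=\Theta(h+i\Gamma h).
\end{equation}

Fix an orthonormal basis $h_1,\dots,h_D$ of $\mathcal H$. For a small $g>0$ put
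\[
J_jf=f-g(h_j,f)h_j,\qquad Q_j(f)=g(f,\Gamma h_j)^2-g(1-g)(f,h_j)^2,
\]
\[
Q(f)=\sum_{j=1}^DQ_j(J_{j+1}\cdots J_Df).
\]
Then $J_1\cdots J_D=(1-g)\id$. For $f\in\mathcal H$ we have
\[
Q(f)=g\big(\|\Gamma f\|_\tau^2-\|f\|_\tau^2\big)+O(g^2)\|f\|_\tau^2 .
\]
So for small $g$ the form $-Q$ is positive definite on $\mathcal H$, and it is of size $O(g)$.

2. \emph{The channel.} Choose $C_0$ so large that $\tau_b=\tau+\Theta b/(C_0\|b\|_\tau)$ is a state for every nonzero $b\in\mathcal H$. The \emph{displacement by $b$} applies to every site the channel
\[
\Delta_b(x)=(1-q)x+q(\Tr x)\tau_b,\qquad q=\min\{C_0\|b\|_\tau m^{-1/2},\,m^{-1/4}\},
\]
with $\Delta_0=\id$. For fixed $b$ and large $m$,
\begin{equation}\label{displ}
\Delta_b(x)=x+(\Tr x)\frac{\Theta b}{\sqrt m}-q\big(x-(\Tr x)\tau\big).
\end{equation}

For a unit vector $h\in\mathcal H$ let $F=m^{-1/2}\sum_{i=1}^mh^{(i)}$, where $h^{(i)}$ acts on site $i$. The \emph{feedback step for $h$} performs the measurement with Kraus operators
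\[
K_y=(g/2\pi)^{1/4}e^{-g(y-F)^2/4},\qquad y\in\mathbb R,
\]
and then displaces by $-gyh$.

The channel $G_m$ performs the feedback steps for $h_1,\dots,h_D$ in this order. Finally it displaces by a centred Gaussian vector $b\in\mathcal H$ with $\E(f,b)^2=-Q(f)$.

3. \emph{An average of tensor powers.} Write
\[
K_y=(g/2\pi)^{1/4}e^{-gy^2/4}\,\E\,e^{(gy/2+ip)F},
\]
with $p$ centred Gaussian of variance $g/2$. Use independent variables $p,p'$ on the two sides of the input, and substitute
\[
y=\xi_1/\sqrt g,\qquad p+p'=\sqrt g\,\xi_2,\qquad p-p'=\sqrt g\,\xi_3 .
\]
The feedback step becomes the average, over independent standard Gaussians $\xi_1,\xi_2,\xi_3$, of the $m$-th tensor power of the linear map
\begin{equation}\label{onesite}
x\mapsto\Delta_{-\sqrt g\,\xi_1h}\big(e^{zh/\sqrt m}\,x\,e^{z'h/\sqrt m}\big).
\end{equation}
Here $z+z'=w:=\sqrt g(\xi_1+i\xi_2)$ and $z-z'=i\sqrt g\,\xi_3$. Consequently
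\[
G_m(e_m(u))=\E\,x_m(t)^{\otimes m},
\]
where $t$ is a standard Gaussian vector in $\mathbb R^{4D}$. The operator $x_m(t)$ arises from $\tau+u/\sqrt m$ by $D$ maps of the form (\ref{onesite}) and one displacement.

We claim that for all $m$ and $t$
\begin{equation}\label{dom}
|x_m(t)|^m\le\exp\big(C(g|t|^2+|u|^2)\big).
\end{equation}
Put $\epsilon^2=(g|t|^2+|u|^2)/m$. All the parameters $z,z',b$ that occur are $O(\epsilon\sqrt m)$.

Suppose first $\epsilon\le1$. Each of the maps preserves the pair of estimates $x=\tau+O(\epsilon)$ and $\Tr x=1+O(\epsilon^2)$. For the trace, note that $\Delta_b$ preserves it and that $\Tr hx=O(\epsilon)$. Hence
\[
|x_m(t)|^2=|\Tr x_m(t)|^2+|x_m(t)-(\Tr x_m(t))\tau|^2\le1+C\epsilon^2 .
\]
If $\epsilon>1$, each map multiplies the trace norm by at most $e^{C\epsilon}$. Then $|x_m(t)|\le Ce^{C\epsilon}\le e^{C'\epsilon^2}$. This proves (\ref{dom}). We now fix $g$ so small that also $Cg<1/4$ in (\ref{dom}), which makes its right side integrable.

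4. \emph{The limit.} Fix $t$, and write the current one-site operator as
\[
(1+c_m/m)\tau+\Theta a_m/\sqrt m,\qquad a_m\in\mathcal H_{\mathbb C}.
\]
Initially $c_m=0$ and $\Theta a_m=u$. Suppose $(c_m,a_m)\to(c,a)$ before a step. By (\ref{displ}), a displacement by $b$ changes the limit to $(c,a+b)$. By (\ref{leftright}) and a Taylor expansion, the map (\ref{onesite}) changes it to
\[
c'=c+w(h,a)+\tfrac12w^2,\qquad a'=a+i\sqrt g\,\xi_2h+\sqrt g\,\xi_3\Gamma h .
\]
Let $(c(t),a(t))$ be the final limit and $u(t)=\Theta a(t)$. The function $|e^{c(t)}|e^{|u(t)|^2/2}$ is the limit of the left side of (\ref{dom}). So the Gaussian integrals below converge absolutely.

For $\alpha,\beta\in\mathbb C$, integration over $\xi_1$ and then $\xi_2$ gives
\[
\E\exp\big(w\alpha+\tfrac12w^2+i\sqrt g\,\xi_2\beta\big)=\exp\big(-g\alpha\beta-\tfrac12g(1-g)\beta^2\big).
\]
Take $h=h_j$, $\alpha=(h_j,a)$ and $\beta=(f,h_j)$ with $f\in\mathcal H_{\mathbb C}$, and integrate also over $\xi_3$. For the $j$-th step we find
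\[
\E\,e^{c'+(f,a')}=e^{Q_j(f)/2}\,e^{c+(J_jf,a)} .
\]
The last displacement contributes the factor $e^{-Q(f)/2}$. Going backwards through the steps, the quadratic terms cancel by the definition of $Q$, and $f$ is replaced by $(1-g)f$. Every linear functional on $V$ has the form $\Theta a\mapsto(f,a)$. So with $u^*=(1-g)u$ we obtain
\begin{equation}\label{gen}
\E\,e^{c(t)+\langle v,u(t)\rangle}=e^{\langle v,u^*\rangle}\qquad\text{for all }v\in V.
\end{equation}

5. \emph{Convergence in norm.} Let $t'$ be an independent copy of $t$. By (\ref{dom}) and dominated convergence,
\[
|G_m(e_m(u))|^2=\E\langle x_m(t),x_m(t')\rangle^m\to\E\,e^{\overline{c(t)}+c(t')+\langle u(t),u(t')\rangle}.
\]
Applying (\ref{gen}) to $t'$ and then, conjugated, to $t$, we see that this limit is $e^{|u^*|^2}$. In the same way $\langle e_m(u^*),G_m(e_m(u))\rangle\to e^{|u^*|^2}$. Also $|e_m(u^*)|^2\to e^{|u^*|^2}$. Expanding the squared distance proves the first assertion.

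6. \emph{Communication.} All outcomes $y$ and vectors $b$ will be known to Alice. For a displacement she selects each site with probability $q\le m^{-1/4}$ and prepares $\tau_b$ for the selected sites. She sends Bob their list and his parts. With probability tending to one, uniformly in $b$, at most $2m^{3/4}$ sites are selected; otherwise she aborts.

For a measurement Alice prepares a pointer with wave function $\varphi(y)=(g/2\pi)^{1/4}e^{-gy^2/4}$. Let $\hat p$ be its momentum. Applying $e^{-i\hat p\otimes F}$ and reading the position gives the Kraus operators $K_y$. Replace $\hat p$ by $\hat p_m=\hat p\,\one_{\{|\hat p|\le m^{1/4}\}}$. The resulting error is controlled by the momentum tail of $\varphi$, so it tends to zero uniformly in the input. Now
\[
\hat p_m\otimes F=sH,\qquad s=m^{3/4}\|h\|_\infty,\qquad H=\frac1m\sum_{i=1}^m\frac{\hat p_m}{m^{1/4}}\otimes\frac{h^{(i)}}{\|h\|_\infty}.
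\]
Each term of the sum is a self-adjoint contraction. It therefore has a unitary dilation $U_i$ using one ancilla qubit. With the index in uniform superposition, $H$ is a compression of $\sum_i|i\rangle\langle i|\otimes U_i$. Apply (Q2) with error $1/m$; the same circuit works for every value of the momentum. By (Q1) it costs $O(m^{3/4}\log m)$ qubits.
\end{proof}

\subsection{Damping implies refreshing}

\begin{proof}[Proof of Theorem \ref{refresh}]
1. Write $\tau=\sum_ap_a|a\rangle\langle a|$. Let $\psi$ be the projection onto $\sum_a\sqrt{p_a}|a\rangle\otimes|a\rangle\in K\otimes Z$, where $Z$ is a copy of $K$. Every extension of $\tau^{\otimes m}$ arises from $\psi^{\otimes m}$ by a channel on $Z^{\otimes m}$. So it suffices to treat $\omega=\psi^{\otimes m}$.

The operators $f_{ab}=(p_ap_b)^{1/4}|a\rangle\langle b|$ form an orthonormal basis for $\langle\cdot,\cdot\rangle$, and $\psi=\sum_{a,b}f_{ab}\otimes f_{ab}$. Hence
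\[
\psi^{\otimes m}=\sum_xx\otimes\overline x
\]
for every orthonormal basis $\{x\}$ of the operators on $K^{\otimes m}$. The bar denotes entrywise conjugation in the eigenbasis.

2. Fix $\delta\in(0,1)$ and put $\theta=1-\delta$. Alice and Bob replace each site by a fresh copy of $\tau$, independently with probability $\delta$. Then they apply a uniformly random permutation to the sites. With shared randomness this costs at most $C\delta m$ qubits, except with vanishing probability. Call the resulting state $\omega^m$.

Let $u_1,\dots,u_D$ be an orthonormal basis of $V$. For a multi-index $\alpha\in\mathbb N_0^D$ with $|\alpha|\le m$, let $s_\alpha$ be the normalized symmetric tensor with $\alpha_i$ factors $u_i$ and $m-|\alpha|$ factors $\tau$. The replacement fixes $\tau$ and multiplies $V$ by $\theta$. The random permutation is the orthogonal projection onto symmetric tensors. Therefore
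\[
\omega^m=\sum_{|\alpha|\le m}\theta^{|\alpha|}s_\alpha\otimes\overline{s_\alpha}.
\]

3. Let $u=\sum_iz_iu_i$ be complex Gaussian with density $(\pi\theta)^{-D}e^{-|u|^2/\theta}$. Then $\E e^{|u|^2}=\delta^{-D}<\infty$. We have
\[
e_m(u)=\sum_{|\alpha|\le m}z^\alpha\sqrt{\frac{\gamma_{m,|\alpha|}}{\alpha!}}\,s_\alpha,\qquad\gamma_{m,k}=\frac{m!}{(m-k)!\,m^k}\in[0,1].
\]
Since $\E z^\alpha\overline{z^\beta}=\delta_{\alpha\beta}\,\alpha!\,\theta^{|\alpha|}$, it follows that
\begin{equation}\label{gaussrep}
\Big|\omega^m-\E\,e_m(u)\otimes\overline{e_m(u)}\Big|^2=\sum_{|\alpha|\le m}\theta^{2|\alpha|}(1-\gamma_{m,|\alpha|})^2\longrightarrow0 .
\end{equation}
Here we used $\gamma_{m,k}\to1$ for fixed $k$, and $\sum_\alpha\theta^{2|\alpha|}<\infty$.

4. Now apply $G_m$ a fixed number $j$ of times. Channels contract the trace norm, also on operators which are not self-adjoint. So Lemma \ref{damp} and (\ref{enorm}) give, for each $u$,
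\[
\limsup_{m\to\infty}\|G_m^j(e_m(u))-\tau^{\otimes m}\|_1\le\big(e^{(1-g)^{2j}|u|^2}-1\big)^{1/2}.
\]
Note that $\E\,\overline{e_m(u)}=\tau^{\otimes m}$. By (\ref{gaussrep}),
\begin{eqnarray*}
&&\limsup_{m\to\infty}\|(G_m^j\otimes\id)(\omega^m)-\tau^{\otimes m}\otimes\tau^{\otimes m}\|_1\\
&\le&\limsup_{m\to\infty}\E\Big[\|G_m^j(e_m(u))-\tau^{\otimes m}\|_1\,\|e_m(u)\|_1\Big]\\
&\le&\E\Big[\big(e^{(1-g)^{2j}|u|^2}-1\big)^{1/2}e^{|u|^2/2}\Big].
\end{eqnarray*}
The last step is Fatou's lemma, with the integrable bound $2e^{|u|^2}$. The final expression tends to zero as $j\to\infty$, by dominated convergence.

For fixed $\delta$ and $j$ the protocol uses $C\delta m+o(m)$ qubits. Choose first $\delta$ small and then $j$ large. A diagonal sequence gives the theorem.
\end{proof}

\subsection{Refreshing implies the equivalence\label{prfequiv}}

Refreshing turns correlated copies into independent copies of their marginal. That marginal is only close to the target, so one more step is needed. It takes some care if the target is not faithful.

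\begin{lemma}\label{repair}
For every state $\sigma$ on $X$ and every $\eta>0$ there is $\varepsilon>0$ with the following property. If $\|\sigma'-\sigma\|_1\le\varepsilon$ and $m$ is large, some $\eta m$-qubit protocol maps $\sigma'^{\otimes m}$ to within $\eta$ of $\sigma^{\otimes m}$.
\end{lemma}

\begin{proof}
1. Let $\Pi_0$ be the support projection of $\sigma$ and $\Pi_1=\one-\Pi_0$. For $x\in\{0,1\}^m$ put $\Pi_x=\bigotimes_i\Pi_{x_i}$. In the state $\sigma'^{\otimes m}$ the bits $x_i$ are independent, and equal to $1$ with probability $\varepsilon'=\Tr\sigma'\Pi_1\le\varepsilon$. Call site $i$ \emph{bad} if $x_i=1$.

On the range of $\Pi_x$, the reflection $\Pi_0-\Pi_1$ at site $i$ acts as $(-1)^{x_i}$. So by (Q1) a quantum query to $x$, among $b$ given sites, costs $O(\log b)$ qubits. Alice can mask the sites already known to be bad.

Let $j_0$ be large and $\varepsilon\le4^{-j_0}$. For $j=j_0,\dots,\lceil\log_2m\rceil$, partition the sites into $\lceil m/2^j\rceil$ intervals of length at most $2^j$. In each interval use (Q3) to search for a bad site not yet found. If the search succeeds, read all the bits of that interval one by one, at a cost $O(2^j)$.

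In each stage an undetected bad site is found with probability at least $3/4$. Hence a given site is bad and undetected at the start of stage $j$ with probability at most $4^{-j}$. The expected cost of stage $j$ is thus
\[
O(m2^{-j})\cdot O(j2^{j/2})+m4^{-j}\cdot O(2^j)=O(mj2^{-j/2}).
\]
The expected total cost is $O(mj_02^{-j_0/2})$. At the end $x$ is known, except with probability at most $1/m$.

2. After purification this procedure is an isometry $\sum_x\Pi_x\otimes|\chi_x\rangle$, where $\chi_x$ is the final state of the work registers. Replace each $\chi_x$ by its normalized component with the correct output $x$ (by any unit vector with this output, if that component vanishes). On a purification of $\sigma'^{\otimes m}$ this changes the result by at most $\sqrt{2/m}$ in norm. The modified isometry implements exactly the measurement $\{\Pi_x\}$.

Now replace the bad sites by fresh copies of $\sigma$, at an expected cost $O(\varepsilon m)$. Up to a vanishing error the result is $\sigma''^{\otimes m}$, where
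\[
\sigma''=\Pi_0\sigma'\Pi_0+\varepsilon'\sigma .
\]

3. The state $\sigma''$ is supported by $\Pi_0$ and satisfies $\|\sigma''-\sigma\|_1\le2\varepsilon$. If $\lambda$ is the least nonzero eigenvalue of $\sigma$, then $\sigma''\le(1+2\varepsilon/\lambda)\sigma$. So $\sigma=(1-q)\sigma''+q\xi$ for a state $\xi$ and some $q\le2\varepsilon/\lambda$. Replacing each site by $\xi$ with probability $q$ turns $\sigma''^{\otimes m}$ into $\sigma^{\otimes m}$.

The expected cost of the whole protocol, divided by $m$, is as small as we wish if $j_0$ is large. Abort when $\eta m$ qubits have been used. By Markov's inequality the additional error is as small as we wish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{equiv}]
1. The inequality $R\le R_c$ follows by using a trivial catalyst.

2. Let $0<r<R_c(\rho\to\sigma)$ and $\eta>0$. Take $\varepsilon$ from Lemma \ref{repair}, and then $l,k,\kappa$ and a channel as in the definition of $R_c$. After a random cyclic shift of the output, all $k$ marginals equal one state $\sigma'$ with $\|\sigma'-\sigma\|_1\le\varepsilon$.

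As in \cite{gks}, prepare $\kappa$ from a fixed number $c$ of ebits and use it $t\ge c/\eta$ times in succession, each time on a new block $\rho^{\otimes l}$. Before each use the catalyst has marginal $\kappa$ and is independent of the new block. So we obtain a state $\omega$ on $tk$ sites, all of whose marginals are $\sigma'$.

Given $n$ copies of $\rho$, repeat this independently $m=\lfloor n/(tl)\rfloor$ times. View $\omega^{\otimes m}$ as an array with $m$ rows and $tk$ columns. Each column is in the state $\sigma'^{\otimes m}$. Apply Theorem \ref{refresh} to the columns one after another, with $Y$ consisting of the remaining columns. The number of columns is fixed. So we obtain $\sigma'^{\otimes tkm}$ with a vanishing error and $o(n)$ further ebits.

We have $tkm\ge rn-tk$. Prepare the boundedly many missing copies directly and discard any surplus, leaving $\lfloor rn\rfloor$ copies. Then apply Lemma \ref{repair}. The total error is at most $\eta+o(1)$, and at most $\eta n+\eta rn+o(n)$ ebits have been used. Since $\eta$ is arbitrary, $r\le R_+(\rho\to\sigma)$.

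3. Let $\rho$ be distillable and $0<r'<r<R_+(\rho\to\sigma)$. Use a fraction $r'/r$ of the $n$ copies for the conversion at rate $r$. For small $\eta$ the required $\eta n$ ebits can be distilled from the remaining copies, with vanishing error. Hence $r'\le R(\rho\to\sigma)$.
\end{proof}

\section{Refreshing implies a Sanov theorem and the strong converse\label{secsanov}}

We first turn the achievability statement into a lower bound, which holds for arbitrary correlated states at every block length.

\begin{proposition}\label{super}
For every $n$ and every state $\omega$ on $X^{\otimes n}$,
\[
\log\SN(\omega)\ge E_F(\omega)\ge E_C(\omega)\ge nE_C(\overline\omega).
\]
Moreover $E_C(\omega)\ge E_C(\omega_1\otimes\dots\otimes\omega_n)$.
\end{proposition}

\begin{proof}
Prepare $\omega^{\otimes m}$ at a rate arbitrarily close to $E_C(\omega)$, and refresh its $n$ columns in turn. As $m\to\infty$ this gives $(\omega_1\otimes\dots\otimes\omega_n)^{\otimes m}$ with vanishing error and $o(m)$ additional ebits. This proves the last assertion. If each copy of $\omega$ is first subjected to an independent random cyclic shift, the result is $\overline\omega^{\otimes nm}$ instead. So $E_C(\omega)\ge nE_C(\overline\omega)$.
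\end{proof}

Fix informationally complete measurements on $A$ and on $B$, and let $(M_a)_{a\in\mathbb A}$ be their product. Put $P_\sigma(a)=\Tr\sigma M_a$. The affine map $\sigma\mapsto P_\sigma$ is injective. An event $W\subseteq\mathbb A^n$ defines the test $\sum_{a^n\in W}M_{a_1}\otimes\dots\otimes M_{a_n}$. We write $\nu$ for the empirical distribution of a string. For a nonempty set $\Omega$ of states on $X$ put $E_C(\Omega)=\inf_{\sigma\in\Omega}E_C(\sigma)$.

\begin{theorem}\label{sanov}
Let $0\le R<E_C(\Omega)$. There are $c,\eta>0$ and events $W_n\subseteq\mathbb A^n$ with the following properties. Each $W_n$ contains every string with $\|\nu-P_\sigma\|_\infty\le\eta$ for some $\sigma\in\Omega$. For all large $n$ the corresponding tests $T_n$ satisfy
\begin{equation}\label{typ}
\Tr\sigma^{\otimes n}T_n\ge1-e^{-cn}\qquad\text{for all }\sigma\in\Omega,
\end{equation}
and
\begin{equation}\label{sep}
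\Tr\omega T_n\le e^{-cn}\qquad\text{for all states $\omega$ with }\SN(\omega)\le e^{nR}.
\end{equation}
For $R>E_C(\Omega)$ no sequence of tests has both properties, even with $e^{-cn}$ replaced by $1/3$.
\end{theorem}

\begin{proof}
1. Choose $R<R'<E_C(\Omega)$. By continuity of $E_C$ and compactness, there is $\eta>0$ such that $E_C(\sigma')\ge R'$ whenever $\sigma'$ is a state with $\|P_{\sigma'}-P_\sigma\|_\infty\le5\eta$ for some $\sigma\in\Omega$.

Cut $\Omega$ into finitely many slices, in each of which $P_\sigma$ stays within $\eta$ of $P_{\sigma_0}$ for one representative $\sigma_0\in\Omega$. Let $W_n$ be the union, over these representatives, of the events
\[
\{\|\nu-P_{\sigma_0}\|_\infty\le2\eta\}.
\]
Then $W_n$ contains the required strings, and (\ref{typ}) follows from Hoeffding's inequality \cite{hoeffding}. It remains to prove (\ref{sep}) for one slice.

2. We use a sampling argument of the kind familiar from quantum cryptography \cite{bf}. Fix $\delta\in(0,1/3)$ with $(1-\delta)R'>R$, and put $k=\lceil\delta n\rceil$. Measure all sites of $\omega$, and choose independently a uniformly random set $S$ of $k$ sites. Let $\nu_S$ and $\nu_{S^c}$ be the empirical distributions on $S$ and on its complement.

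Hoeffding's inequality for sampling without replacement shows that the event $\mathcal B=\{\|\nu_S-\nu\|_\infty>\eta/2\}$ has probability at most
\[
\beta=2|\mathbb A|e^{-k\eta^2/2}.
\]
For large $n$ we have $k\le n-k$, and so $\|\nu_S-\nu_{S^c}\|_\infty\le\eta$ outside $\mathcal B$. Put $\mathcal G=\{\|\nu_S-P_{\sigma_0}\|_\infty\le3\eta\}$. Then
\begin{equation}\label{slice}
\Pr\{\|\nu-P_{\sigma_0}\|_\infty\le2\eta\}\le\Pr(\mathcal G)+\beta .
\end{equation}

3. The event $\mathcal G$ is decided by local measurements on $S$ alone. Let $\omega'$ be the state of the other $n-k$ sites, before they are measured, conditioned on $\mathcal G$. Then $\SN(\omega')\le e^{nR}$. Moreover $P_{\overline{\omega'}}=\E[\nu_{S^c}\mid\mathcal G]$, so that
\[
\|P_{\overline{\omega'}}-P_{\sigma_0}\|_\infty\le4\eta+\beta/\Pr(\mathcal G).
\]
If $\Pr(\mathcal G)\ge\beta/\eta$, this is at most $5\eta$. Proposition \ref{super} then gives $nR\ge(n-k)R'$, which is false for large $n$. Hence $\Pr(\mathcal G)<\beta/\eta$. Inserting this into (\ref{slice}) and summing over the slices proves (\ref{sep}).

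4. If $R>E_C(\sigma)$ for some $\sigma\in\Omega$, there are states of Schmidt number at most $e^{nR}$ whose distance from $\sigma^{\otimes n}$ tends to zero. This proves the last assertion.
\end{proof}

\begin{corollary}[Exponential strong converse]\label{strong}
For every bipartite state $\sigma$ and $0\le R<E_C(\sigma)$ there is $c>0$ such that, for all large $n$, every state $\omega$ prepared by LOCC from a maximally entangled state of rank at most $e^{nR}$ satisfies
\[
\big\|\sqrt\omega\sqrt{\sigma^{\otimes n}}\big\|_1^2\le4e^{-cn}.
\]
\end{corollary}

\begin{proof}
Take $\Omega=\{\sigma\}$. The fidelity does not decrease under the measurement $\{T_n,\one-T_n\}$. So its square root is at most $(\Tr\omega T_n)^{1/2}+(\Tr\sigma^{\otimes n}(\one-T_n))^{1/2}$.
\end{proof}

\section{The correlated case\label{seccorr}}

Let $\Psi$ be a stationary state of the two-sided chain with one-site space $X$. Denote by $\Psi^{(n)}$ its density operator on $n$ consecutive sites. Proposition \ref{super}, applied to blocks of length $k$, gives $E_C(\Psi^{(n)})\ge\lfloor n/k\rfloor E_C(\Psi^{(k)})$. Hence the \emph{cost density}
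\[
e(\Psi):=\lim_{n\to\infty}\frac1nE_C(\Psi^{(n)})=\sup_k\frac1kE_C(\Psi^{(k)})
\]
exists. It equals $E_C(\sigma)$ for the iid state with marginal $\sigma$.

A decomposition $\Psi^{(n)}=\sum_xp_x|\phi_x\rangle\langle\phi_x|$ defines a random variable $L_n\ge0$ as follows. Draw $x$ with probability $p_x$. Then draw an eigenvalue $\lambda$ of Alice's marginal of $\phi_x$ with probability $\lambda$, counting multiplicities, and put $L_n=-\frac1n\log\lambda$. The mean of $nL_n$ is the average entanglement entropy of the decomposition. We call the decomposition optimal if this mean is $E_F(\Psi^{(n)})$.

\begin{theorem}\label{ergodic}
Let $\Psi$ be ergodic and $0\le R<e(\Psi)$. Then
\[
\inf\{\|\omega-\Psi^{(n)}\|_1:\SN(\omega)\le e^{nR}\}\to2,
\]
and $\Pr\{L_n<R\}\to0$ for every sequence of decompositions. Moreover, the following statements are equivalent:
\begin{itemize}
\item[1.] $\frac1nE_F(\Psi^{(n)})\to e(\Psi)$.
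\item[2.] For optimal decompositions, $L_n\to e(\Psi)$ in probability (AEP).
\item[3.] For each $R'>e(\Psi)$ there are states $\omega^n$ with $\SN(\omega^n)\le e^{nR'}$ and $\|\omega^n-\Psi^{(n)}\|_1\to0$.
\end{itemize}
\end{theorem}

\begin{remark}
By (\ref{hht}), statement 1 holds for every iid state. Thus the Schmidt spectra of optimal decompositions of $\sigma^{\otimes n}$ concentrate at the exponent $E_C(\sigma)$. For a general ergodic state, statement 1 plays the part of the HP-condition of \cite{source}. We do not know whether it always holds.
\end{remark}

\begin{proof}
1. Choose $k$ with $E_C(\Psi^{(k)})>kR$. By \cite{qsm}, $\Psi$ is the uniform mixture of the $k$ translates of a state which is ergodic for the $k$-th power of the shift. By convexity, one of the translates has a $k$-site marginal $\sigma$ with $E_C(\sigma)>kR$.

Apply Theorem \ref{sanov} to the system $X^{\otimes k}$, with the $k$-fold product measurement, $\Omega=\{\sigma\}$ and a rate strictly between $kR$ and $E_C(\sigma)$. Use it on $\lfloor n/k\rfloor-1$ consecutive blocks, starting at each of the $k$ possible offsets. This gives $k$ events for the same measurement of the $n$ sites. Let $T_n$ be the test of their union.

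By (\ref{sep}), $\Tr\omega T_n\to0$ uniformly over the states with $\SN(\omega)\le e^{nR}$. For each translate there is an offset at which the blocks have marginal $\sigma$. At that offset their empirical distribution tends to $P_\sigma$ in probability, by the mean ergodic theorem. So $\Tr\Psi^{(n)}T_n\to1$, and the first assertion follows.

2. Let $\phi_x'$ be the part of the Schmidt expansion of $\phi_x$ with eigenvalues $\lambda>e^{-nR}$. It has Schmidt rank at most $e^{nR}$ and norm at most one. Insert $\one=(\one-T_n)+T_n$ and apply the Cauchy--Schwarz inequality, as in the estimate for two typical projections in \cite{source}. This gives
\begin{eqnarray*}
\Pr\{L_n<R\}&=&\sum_xp_x\langle\phi_x|\phi_x'\rangle\\
&\le&\big(\Tr\Psi^{(n)}(\one-T_n)\big)^{1/2}+\max_x\langle\phi_x'|T_n|\phi_x'\rangle^{1/2}\longrightarrow0 .
\end{eqnarray*}

3. The implication $1\Rightarrow2$ is the argument of \cite{source} for the relative AEP. Since $L_n\ge0$ and part 2 holds for every $R<e(\Psi)$, we have $\E(e(\Psi)-L_n)_+\to0$. By statement 1, $\E L_n\to e(\Psi)$. Hence
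\[
\E|L_n-e(\Psi)|=\E L_n-e(\Psi)+2\,\E(e(\Psi)-L_n)_+\to0 .
\]

For $2\Rightarrow3$, keep in each $\phi_x$ the Schmidt terms with $\lambda\ge e^{-nR'}$ and normalize; if none is left, take a product vector. The resulting mixture has Schmidt number at most $e^{nR'}$. Its distance from $\Psi^{(n)}$ is at most $2\Pr\{L_n>R'\}^{1/2}$.

For $3\Rightarrow1$, the asymptotic continuity of $E_F$ gives $\limsup\frac1nE_F(\Psi^{(n)})\le e(\Psi)$. The matching lower bound follows from $E_F\ge E_C$.
\end{proof}

\section{Catalysis of a single copy and other corollaries\label{seccor}}

We say that $\rho$ is \emph{catalytically convertible} into $\sigma$ if the condition in the definition of $R_c$ can be met with $l=k=1$ for every $\varepsilon>0$.

\begin{corollary}
A distillable state $\rho$ is catalytically convertible into $\sigma$ if and only if $R(\rho\to\sigma)\ge1$.
\end{corollary}

\begin{proof}
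That $R(\rho\to\sigma)\ge1$ implies catalytic convertibility is proved in \cite{kds}. Conversely, catalytic convertibility gives $R_c(\rho\to\sigma)\ge1$, and Theorem \ref{equiv} applies.
\end{proof}

\begin{corollary}
For every bipartite state $\sigma$, the entanglement cost with a correlated catalyst equals $E_C(\sigma)$. This remains true if only the average one-site marginal of the output is required to approximate $\sigma$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{equiv} with an ebit as the source.
\end{proof}

In particular, for the distillable states whose distillable entanglement is smaller than their cost (see \cite{vc} for an example), catalysts do not narrow the gap at all.

The last corollary is a regularized form of the correspondence of Matsumoto, Shimono and Winter \cite{msw}. It shows that the classical capacity of a channel is approached by ensembles whose average input is a tensor power of a single-use state. We write $S$ for the von Neumann entropy.

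\begin{corollary}
Let $\mathcal N(\rho)=\Tr_BU\rho U^*$ be a finite-dimensional channel, where $U$ is an isometry into $A\otimes B$. Its classical capacity is
\[
C(\mathcal N)=\max_\rho\big\{S(\mathcal N(\rho))-E_C(U\rho U^*)\big\}.
\]
\end{corollary}

\begin{proof}
By the coding theorem \cite{holevo,sw} and \cite{msw},
\[
C(\mathcal N)=\lim_{n\to\infty}\frac1n\max_\omega\big\{S(\mathcal N^{\otimes n}(\omega))-E_F(U^{\otimes n}\omega U^{*\otimes n})\big\}.
\]
The choice $\omega=\rho^{\otimes n}$ and (\ref{hht}) give one inequality. For the other, the first term is at most $nS(\mathcal N(\overline\omega))$ by subadditivity and concavity. The second is at least $nE_C(U\overline\omega U^*)$ by Proposition \ref{super}.
\end{proof}

\section{Conclusions}

A protocol that produces the correct one-site statistics can be turned, at no cost in rate, into one that produces independent copies. Hence the entanglement cost is already enforced by these statistics. A typical support defined by local measurements separates $\sigma^{\otimes n}$ exponentially well from every state that is cheaper to prepare. The same mechanism identifies catalytic with asymptotic conversion for all distillable sources.

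Some questions are not decided here. For a source which is not distillable, Theorem \ref{equiv} needs a vanishing rate of ebits, and we do not know whether these can be dispensed with. The exponent in Corollary \ref{strong} is shown to be positive but is not determined. For general ergodic sources the lower bound $e(\Psi)$ is unconditional, whereas its achievability is only shown to be equivalent to statement 1 of Theorem \ref{ergodic}. Finally, Proposition \ref{super} compares a correlated state with the product of its marginals; it does not decide whether $E_C$ is additive on products of different states.

\end{document}
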